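# Bubble towers inside the ODE blow-up for the energy-critical wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study radial solutions of the focusing energy-critical wave equation in dimensions $D\ge7$. For every $N\ge 1$ we construct a solution with smooth, compactly supported data whose energy norm diverges in finite time, and which resolves in the light cone into the ODE blow-up plus $N$ concentric ground states with explicit scales. Self-similar blow-up and bubbling can therefore occur at the same point. In particular, type I singularities need not obey the ODE rate, and need not converge to a self-similar profile in the energy norm.

## 1. Introduction

### 1.1. Setting of the problem

We consider radial solutions of
$$\partial_t^2u-\Delta u=f(u):=|u|^{p-1}u,\qquad x\in\mathbb R^D,\qquad p=\frac{D+2}{D-2}.\tag{1.1}$$
Put $a=\frac{D-2}2$, $\boldsymbol u=(u,\partial_tu)$ and
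$$\|\boldsymbol u\|^2_{\mathcal E(R)}=\int_0^R\Big((\partial_tu)^2+(\partial_ru)^2+\frac{u^2}{r^2}\Big)r^{D-1}dr,\qquad \mathcal E=\mathcal E(\infty).$$
The conserved energy is denoted by $E$. By time reversal, we may place the blow-up at $t=0$ and approach it from $t>0$.

Two explicit solutions organize the theory. They are the ground state and the ODE solution,
$$W(r)=\Big(1+\frac{r^2}{D(D-2)}\Big)^{-a},\qquad U(t)=\kappa t^{-a},\quad \kappa=(a(a+1))^{a/2}.$$
We write $W_\lambda=\lambda^{-a}W(\cdot/\lambda)$ and $\boldsymbol W_\lambda=(W_\lambda,0)$.

A blow-up is of *type II* if the $\mathcal E$ norm stays bounded, and of *type I* if this norm tends to infinity. Jendrej and Lawrie [JL] proved that for $D\ge4$ every radial type II solution resolves into finitely many bubbles $\pm\boldsymbol W_{\lambda_j(t)}$ and a regular part. See [DKM1, DKM2, DKMM, CDKM] for odd $D$ and for $D=4,6$.

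Type I blow-up is outside the scope of these theorems. It is often called ODE blow-up, after its standard example $U$. This suggests a dichotomy: a singularity is either made of bubbles, or it is asymptotically self-similar. We show that this dichotomy is false, even for smooth radial data.

### 1.2. Statement of the results

Let $\Lambda=r\partial_r+a$, $c_W=(D(D-2))^a$ and $\omega^2=2a^2c_W\|\Lambda W\|_{L^2}^{-2}$. Given $N$, define
$$\gamma_j=\frac12\Big(\frac{D-2}{D-6}\Big)^{N+1-j}-\frac12,\qquad c_{N+1}=\kappa^{-1/a},\qquad c_j=\big(\omega^{-2}\gamma_jc_{j+1}^a\big)^{\frac1{a-2}}\quad(j\le N).\tag{1.2}$$

**Theorem 1** (Bubble towers on the ODE blow-up). *Let $D\ge7$ and $N\ge1$. There exist $t_0>0$ and radial data $\boldsymbol u(t_0)\in C_c^\infty\times C_c^\infty$ whose solution is defined on $(0,t_0]\times\mathbb R^D$ and has the following properties.*

*(Resolution in the cone) With $\lambda_j(t)=c_j\,t\,|\log t|^{-\gamma_j}$,*
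$$\lim_{t\to0}\Big\|\boldsymbol u(t)-\boldsymbol U(t)-\sum_{j=1}^N\boldsymbol W_{\lambda_j(t)}\Big\|_{\mathcal E(t)}=0.\tag{1.3}$$

*(Isolated singularity) The function $u$ extends continuously to $\{t=0,\ r>0\}$. For a constant $c_*=c_*(D)>0$,*
$$u(0,r)=(c_*+o(1))\,r^{-\frac{D-2}2}\,|\log r|^{\frac{(D-2)^2}{2(D-6)}}\qquad\text{as }r\to0.\tag{1.4}$$

*(Type I) $\|\boldsymbol u(t)\|_{\mathcal E}\to\infty$ as $t\to0$.*

Since $U$ has zero energy density and $\gamma_1\to\infty$ as $N\to\infty$, (1.3) has the following immediate consequences.

**Corollary 2** (Failure of the ODE rate and profile). *Let $D\ge7$ and $n\in\mathbb N$. There is a radial type I solution with smooth, compactly supported data such that:*

1. *$|\log t|^{-n}\,\|u(t)\|_{L^\infty}/U(t)\to\infty$;*
2. *the rescaled solution $(t^au(t,t\,\cdot),t^{a+1}\partial_tu(t,t\,\cdot))$ converges in $\mathcal E(1)$ along no sequence $t\to0$;*
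3. *the energy in $\{r\le t\}$ tends to $NE(\boldsymbol W)$ for some $N\ge n$.*

**Remark 1.1.** Numerical evidence that $U$ describes generic blow-up was given in [BCT], and its stability was proved in [DS, Do, Os], among other works. For subconformal powers, Merle and Zaag established the ODE rate [MZ1] and, in one dimension, the universality of the profile at non-characteristic points [MZ2]. Upper bounds between the conformal and the critical power are in [KSV, HZ]. We know of no earlier solution of (1.1) in which $U$ and a bubble concentrate at the same point. Our data are found by tuning $3N+1$ parameters, so there is no conflict with the expected genericity of $U$.

**Remark 1.2.** For bounded solutions of (1.1), Jendrej [J] constructed a radial two-bubble in infinite time for $D=6$. Shen [Sh] showed that radial solutions have at most one bubble when $D=3$, and Zhang [Zh] excluded pure radial multi-bubbles for $D=4,5$. Non-radial concentric two-bubbles for $D=3$ appear in [CHS]. For equivariant wave maps, towers were built in [JK, KP, HK].

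**Remark 1.3.** The closest precedents are parabolic. Harada [Ha] constructed a solution of the six-dimensional critical heat equation with one bubble on an ODE background of the opposite sign. Exponents of the form (1.2) occur in the heat towers of del Pino, Musso and Wei [dPMW] and of Sun, Wei and Zhang [SWZ]. The positive configuration (1.3), however, has no counterpart for the heat equation with $D\ge7$, where positive solutions blow up at the ODE rate [WW].

**Remark 1.4.** We do not classify type I singularities, and we do not treat $D\le6$. Theorem 1 shows that any extension of soliton resolution to unbounded solutions must allow a self-similar component together with arbitrarily many bubbles.

### 1.3. Summary of the proof

Let $s=-\log t$ and $\lambda_j=t\mu_j(s)$. The background $U$ acts on the bubbles like an additional bubble with $\mu_{N+1}=\kappa^{-1/a}$. The interaction law of [J, JL] then becomes, to leading order,
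$$\mu_j''-\mu_j'=\omega^2\mu_j^{a-1}\mu_{j+1}^{-a}.$$
When $a>2$ there are slow solutions for which $\mu_j''$ is negligible. They give (1.2).

**Step 1: An approximate solution.** We solve the equation in a cone up to an error $O(s^{-k})$, with $k$ arbitrary. High-order approximations and slowly modulated self-similar profiles are familiar from [KST, RR]. Here the scales are corrected through an exact Pohozaev identity, evaluated between consecutive bubbles.

**Step 2: Control of the remainder.** We evolve smooth data towards the singularity. Apart from $3N+1$ scalar components, the remainder is controlled by compactness and a Liouville theorem, a strategy that goes back to [MM]. At the scale of each bubble we use only the RAGE theorem. At the scale of the cone we classify ancient linear waves without incoming radiation. The scalar components are handled by Brouwer's theorem, as in [CMM].

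**Step 3: The exterior of the cone.** Since $U$ is singular on all of $\{t=0\}$, a perturbation could blow up earlier outside the cone. We show that the tail of the largest bubble changes sign before it reaches the cone, and that it delays the blow-up at every $r>0$.

### 1.4. Notational conventions

Throughout, $D\ge7$, so $a>2$ and $p=1+2/a<2$. We set $\ell=D/2=a+1$, so that $p\kappa^{p-1}=\ell(\ell+1)$. The product $\langle\cdot,\cdot\rangle$ and the $L^2$ norm refer to the measure $r^{D-1}dr$.

We fix a smooth cut-off $0\le\chi\le1$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We work in the cone $\{r\le Lt\}$, where $L\ge10$ depends only on $D$ and is chosen in Section 6.3.

## 2. Preliminaries

### 2.1. Local Cauchy theory

We use the following facts from [KM, BCLPZ]; see also [JL, Section 2.2]. Let $S(I)=L^{2(D+1)/(D-2)}(I\times\mathbb R^D)$.

- Data in $\mathcal E$ have a unique solution on any interval $I$ where their free evolution is small in $S(I)$. The smallness depends only on a bound for their norm.
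- Solutions depend continuously on the data, conserve energy, and have finite speed of propagation.
- A solution can be continued as long as its $S$ norm is finite.

By finite speed of propagation, solutions are well defined in truncated cones $\{t_1\le t\le t_0,\ r\le Lt\}$. Such a solution can be continued as long as it stays sufficiently close in $\mathcal E(Lt)$ to a given smooth function of bounded $\mathcal E(Lt)$ norm.

Away from $r=0$, equation (1.1) is a one-dimensional wave equation with locally bounded source. Together with conservation of energy, this justifies the local energy and virial identities used below.

### 2.2. Similarity variables

Write $u=t^{-a}w(s,y)$ with $s=-\log t$ and $y=r/t$. Then (1.1) reads
$$R(w):=\mathcal Dw-\mathcal Aw-f(w)=0,$$
where
$$\mathcal D=\partial_s^2+B\partial_s,\qquad B=D-1+2y\partial_y,\qquad \mathcal A=\Delta-\Lambda(\Lambda+1).$$
For $y<1$ let $z=\sqrt{1-y^2}$. Then $\mathcal A=zy^{1-D}\partial_y(zy^{D-1}\partial_y)-a(a+1)$, so $\mathcal A$ is symmetric for
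$$(g,h):=\int_0^1gh\,z^{-1}y^{D-1}dy.$$

For $w>0$ let $\mathcal L_w=\mathcal A+pw^{p-1}$. With $\psi=y^aw$ we have
$$y^{a+2}(\mathcal Aw+w^p)=(zy\partial_y)^2\psi-a^2\psi+\psi^p.$$
Multiplying this by $\partial_y\psi$, or applying $zy\partial_y$ to it, gives
$$(\mathcal Aw+w^p)\Lambda w\,y^{D-1}=\partial_y\mathcal P[w],\qquad \mathcal P[w]=\frac{y^{2a}}2\big(z^2(\Lambda w)^2-a^2w^2\big)+\frac{y^Dw^{p+1}}{p+1},\tag{2.1}$$
$$\mathcal L_w(z\Lambda w)=z(\Lambda+2)(\mathcal Aw+w^p).\tag{2.2}$$

We use the norm
$$\|v\|^2=\int_0^L(v_s^2+v_y^2+y^{-2}v^2)\,y^{D-1}dy.$$
It is equivalent to the $\mathcal E(Lt)$ norm of $t^{-a}v(s,r/t)$, and $|v|\lesssim y^{-a}\|v\|$.

### 2.3. Linearization at the ground state

Let $H=-\Delta-pW^{p-1}$ act on radial functions. Its kernel in $\dot H^1$ is spanned by $\Lambda W$. It has one negative eigenvalue $-e_0^2$, with an exponentially decaying, $L^2$-normalized eigenfunction $\mathcal Y$. Since $D\ge7$, we have $rW\in L^2$, so $\langle\cdot,\Lambda W\rangle$ is continuous on $\dot H^1$. There is $c>0$ such that
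$$\langle Hh,h\rangle\ge c\|\partial_rh\|_{L^2}^2\quad\text{whenever }\langle h,\mathcal Y\rangle=\langle h,\Lambda W\rangle=0.\tag{2.3}$$
For these facts see [DM] and [JL, Section 2.4].

**Lemma 2.1.** *For each $\rho>0$, the average $\frac1T\int_0^T\|h(\tau)\|^2_{L^2(r\le\rho)}d\tau$ tends to $0$ as $T\to\infty$. The convergence is uniform over radial solutions of $\partial_\tau^2h+Hh=0$ with $\|\boldsymbol h(0)\|_{\mathcal E}\le1$ and both components of $\boldsymbol h(0)$ orthogonal to $\mathcal Y$ and $\Lambda W$.*

*Proof.* By (2.3), the flow is unitary on this invariant subspace for an equivalent norm. Its generator has trivial kernel there. It has no other eigenvalue: the potential is $O(r^{-4})$, so ODE asymptotics exclude positive eigenvalues of $H$. The map $\boldsymbol h\mapsto h|_{r\le\rho}\in L^2$ is compact. The claim is now the RAGE theorem [RS, Theorem XI.115]. ∎

### 2.4. Linearization at the ODE solution

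Let $V_0=\ell(\ell+1)t^{-2}$ and
$$\mathcal A_0:=\mathcal L_\kappa=(1-y^2)\partial_y^2+\Big(\frac{D-1}y-Dy\Big)\partial_y+D.$$
We have $\mathcal A_0z=0$. Reduction of order gives a second solution, analytic on $(0,\infty)$:
$$\Gamma(y)=-2a+a\int_0^1\sigma^{-3/2}\Big[\big(1-\sigma(1-y^2)\big)^{-\ell}-1\Big]d\sigma.$$
Its Frobenius expansion at $0$ gives $y^{2a}\Gamma=1+O(y^2)$, and this estimate may be differentiated with $y\partial_y$. For $y>1$,
$$\Gamma=-\sqrt{y^2-1}\,\Big(c_\Gamma+a\int_{y^2-1}^\infty\frac{d\sigma}{\sigma^{3/2}(1+\sigma)^{\ell}}\Big),\qquad c_\Gamma=a\int_0^\infty\frac{1-(1+\sigma)^{-\ell}}{\sigma^{3/2}}d\sigma>0.$$
Hence
$$|(y\partial_y)^i(\Gamma+c_\Gamma y)|\lesssim1\qquad\text{for }y\ge1,\ i\le2.\tag{2.4}$$

Away from its vertex, $\Theta=t^{-\ell}(t^2-r^2)_+^{1/2}$ is a distributional solution of $(\partial_t^2-\Delta-V_0)\Theta=0$. This follows from $(\partial_t^2-\Delta)(t^2-r^2)_+^{1/2}=D(t^2-r^2)_+^{-1/2}$ and $2\ell=D$. For $h=t^{-a}v(s,r/t)$ set
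$$m[h]=t^{-1}\big(\langle\partial_t\Theta,h\rangle-\langle\Theta,\partial_th\rangle\big).$$
Then $|m|\lesssim\|v\|$ and $m[t^{-\ell}]\ne0$. Testing against spatial mollifications of $\Theta$ gives
$$\frac{dm}{ds}=m+\big\langle(1-y^2)_+^{1/2},(\mathcal D-\mathcal A_0)v\big\rangle.\tag{2.5}$$

**Lemma 2.2** (Liouville lemma). *Let $h$ be a radial solution of $(\partial_t^2-\Delta-V_0)h=0$ in $\{t>1,\ |x|<Lt\}$, with $\sup_t\|\boldsymbol h(t)\|_{\mathcal E(Lt)}<\infty$ and $m[h]=0$. Suppose that $\varphi=r^{a+1/2}h$ satisfies, for $r>0$,*
$$(\partial_t-\partial_r)\varphi(t,r)=-\int_0^\infty(q\varphi)(t+\sigma,r+\sigma)\,d\sigma,\qquad q=V_0-\frac{a^2-1/4}{r^2}.\tag{2.6}$$
*Then $h=0$.*

*Proof.* The hypotheses are invariant under $h\mapsto\lambda^ah(\lambda\,\cdot)$ for $\lambda\ge1$. After mollifying in $\log\lambda$, we may assume that they hold for every $S^kh$, where $S=t\partial_t+r\partial_r+a$.

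The field $X=\partial_t-\partial_r$ commutes with the translation in (2.6). Starting from $|\varphi|\lesssim r^{1/2}$, induction gives $|X^i\varphi|\lesssim t^{1/2-i}$ on $t/4\le r\le Lt$. The same holds with $S^kh$ in place of $h$. Since $X$ and $t\partial_t+r\partial_r$ are linearly independent,
$$|\partial_{t,x}^\beta h|\lesssim_\beta t^{-a-|\beta|}\tag{2.7}$$
in that region. For $r\le t/2$, (2.7) follows by elliptic regularity from $\mathcal A_0v=\mathcal Dv$, because all $\partial_s^kv$ are bounded in $H^1$.

Each $\partial_x^\beta h$ solves the same equation as $h$. Thus
$$e_\beta(t)=\int_{|x|\le Lt}\big(|\nabla_{t,x}\partial_x^\beta h|^2+t^{-2}|\partial_x^\beta h|^2\big)dx$$
satisfies $e_\beta'\ge-Ce_\beta/t$, with $C$ independent of $\beta$. On the other hand, $e_\beta\lesssim_\beta t^{-2|\beta|}$. Therefore $e_\beta=0$ when $2|\beta|>C$, and $h$ is a polynomial in $x$.

Suppose $h\neq0$, and let $d$ be its degree, which is even. The top coefficient solves $c''=V_0c$, so it is a combination of $t^{-\ell}$ and $t^{\ell+1}$. By (2.7) it is $O(t^{-a-d})$. This forces $d=0$ and $h=ct^{-\ell}$, which contradicts $m[h]=0$. ∎

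## 3. The approximate tower

### 3.1. The ansatz

Let $\mu_j=c_js^{-\gamma_j}$ for $1\le j\le N+1$, and let $\delta=\min(1,\gamma_N)$. By (1.2), for $j\le N$,
$$I_j:=\Big(\frac{\mu_j}{\mu_{j+1}}\Big)^a=-\frac{\mu_j\mu_j'}{\omega^2}=\frac{\gamma_j\mu_j^2}{\omega^2s},\qquad \frac{\mu_j}{\mu_{j+1}}\lesssim s^{-\delta}.\tag{3.1}$$

Put $W_j=W_{\mu_j}$ for $j\le N$, and $W_{N+1}=\kappa$. Put $y_0=0$, $y_j=\sqrt{\mu_j\mu_{j+1}}$ for $1\le j\le N$, and $y_{N+1}=L+1$. On $\Omega_j=[y_{j-1},y_j]$ we have $W_i\lesssim W_j$ for all $i$. Our weights are
$$M=\sum_{j\le N}W_j,\qquad \widetilde M=(\mu_1+y)^{-2}M.$$

In this section, functions are defined for large $s$ and are smooth and radial on the ball $\{y\le L+1\}$. We write $\phi=\mathcal O(\varpi)$ if for all $i,n$ there is $C$ with
$$|(s\partial_s)^i(y\partial_y)^n\phi|\le C(\log s)^C\varpi.$$
Define
$$G=1+\big(1-\chi(y/\mu_N)\big)(y^{2a}\Gamma-1)=1+\mathcal O(y^2),\qquad w_0=\kappa+GM.$$
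We call $w$ *admissible* if $w=w_0+\mathcal O(s^{-\delta}M)$. In that case $w\simeq1+M$ and $w^{p-1}\lesssim(\mu_1+y)^{-2}$ for large $s$.

**Proposition 3.1.** *For every $k$ there is an admissible $w$ with $R(w)=\mathcal O(s^{-k})$.*

We begin with the interactions.

**Lemma 3.2.** *Let $w$ be admissible.*

*(a) Let $j\le N$ and $\phi=\mathcal O(W_j)$. Assume $\phi=c(s)y^{-2a}+\mathcal O(\mu_j^2y^{-2}W_j)$ for $y\ge2y_N$. Then $\mathcal L_w(G\phi)=(\Delta+pW_j^{p-1})\phi+\mathcal O(s^{-\delta}\widetilde M)$.*

*(b) If $\phi=\mathcal O(\min(1,M))$, then $\mathcal L_w\phi=\mathcal A_0\phi+\mathcal O(s^{-\delta}\widetilde M)$.*

*(c) $R(w_0)=\mathcal O(s^{-\delta}\widetilde M)$.*

*Proof.* For $i<j\le N+1$ we have $W_iW_j\lesssim(\mu_i/\mu_j)^a(\mu_1+y)^{-2a}$. Hence
$$\min(W_i,W_j)^{p-1}\lesssim s^{-\delta}(\mu_1+y)^{-2}.\tag{3.2}$$
Consider, in cases (a), (b) and (c) respectively, the expressions
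$$(w^{p-1}-\kappa^{p-1})G\phi-W_j^{p-1}\phi,\qquad(w^{p-1}-\kappa^{p-1})\phi,\qquad w_0^p-\kappa^p-p\kappa^{p-1}GM-\sum_{n\le N}W_n^p.$$

On $\Omega_i$ with $i\le N$, we have $G=1+\mathcal O(s^{-\delta})$ and $w=W_i+\mathcal O(s^{-\delta}W_i+\sum_{n\ne i}W_n)$. Also $W_i^{p-1}W_n\lesssim W_n^{p-1}W_i$ there, because $p<2$. So each of the three expressions is $\mathcal O(s^{-\delta}W_i^p+\sum_{n\ne i}W_n^{p-1}W_i)$.

On $\Omega_{N+1}$ we have $M\lesssim1$ and $w=\kappa+\mathcal O(M)$, so each expression is $\mathcal O(M^p)$. By (3.2), all three are $\mathcal O(s^{-\delta}\widetilde M)$ everywhere. This proves (b).

Next, for $\phi$ as in (a),
$$\mathcal A_0(G\phi)-\Delta\phi=\mathcal O(s^{-\delta}\widetilde M).\tag{3.3}$$
Indeed, for $y\le2y_N$ the left side is $\mathcal O(W_j)$, and $y_N^2\lesssim s^{-\delta}$. For $y\ge2y_N$ it is $\mathcal O(\mu_j^2y^{-4}W_j)$, because $\mathcal A_0\Gamma=\Delta y^{-2a}=0$. This proves (a).

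For (c), use (3.3) with $\phi=W_j$, together with $\mathcal A\kappa=-\kappa^p$ and $\mathcal Dw_0=\mathcal O(M/s)$. ∎

### 3.2. An approximate inverse

**Lemma 3.3.** *Let $w$ be admissible and $F=\mathcal O(s^{-k}\widetilde M)$. Assume that $\int_0^{y_j}F\Lambda w\,y^{D-1}dy=\mathcal O(s^{-k-\delta})$ for $j\le N$. Then there is $\phi=\mathcal O(s^{-k}M)$ with $\mathcal L_w\phi=F+\mathcal O(s^{-k-\delta}\widetilde M)$.*

*Proof.* Use the cut-offs $\chi(y/y_j)$, $1\le j\le N$, to write $F=\sum_{j\le N+1}F_j$ with $F_j$ supported in $[y_{j-1},2y_j]$.

*The inner pieces.* Let $j\le N$. Each transition region $y\simeq y_i$ contributes $O(I_i)$ to $\int\widetilde MM\,y^{D-1}dy$. Moreover, $\int_{\Omega_j}\widetilde MW_i\,y^{D-1}dy=\mathcal O(s^{-\delta})$ for $i\neq j$. Therefore
$$\langle F_j,\Lambda W_j\rangle=\int_{\Omega_j}F\Lambda w\,y^{D-1}dy+\mathcal O(s^{-k-\delta})=\mathcal O(s^{-k-\delta}).$$
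We subtract from $F_j$ a bump function supported where $y\simeq\mu_j$, of size $\mathcal O(s^{-k-\delta}\widetilde M)$, so that this product vanishes.

Rescale so that $\mu_j=1$. Let $\Xi$ be a second solution of $H\Xi=0$, normalized by $\rho^{D-1}(\Lambda W\,\Xi'-(\Lambda W)'\Xi)=1$. It is $O(\rho^{-2a})$ at $0$ and $O(1)$ at infinity. Then
$$\phi_j=\Xi\int_0^\rho F_j\Lambda W\,\sigma^{D-1}d\sigma-\Lambda W\int_1^\rho F_j\Xi\,\sigma^{D-1}d\sigma$$
is a smooth solution of $(\Delta+pW^{p-1})\phi_j=F_j$.

We have $F_j=\mathcal O(s^{-k}\rho^{-2}W)$. For $\rho\ge1$ the first integral equals $-\int_\rho^\infty$, so the first term is $\mathcal O(s^{-k}W)$. The second integral costs at most a factor $\log s$, by the support of $F_j$ (and by the boundedness of $F_1$ near $0$). Thus $\phi_j=\mathcal O(s^{-k}W_j)$ in the original variable. For $y\ge2y_j$, $\phi_j$ is a multiple of $\Lambda W_j$, so Lemma 3.2(a) applies to $s^k\phi_j$.

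*The outer piece.* Since $zy^{D-1}(z\Gamma'-z'\Gamma)=-2a$, the equation $\mathcal A_0\phi_{N+1}=F_{N+1}$ is solved by
$$\phi_{N+1}(y)=-\frac1{2a}\Big[\Gamma(y)\int_0^yF_{N+1}\,\sigma^{D-1}d\sigma+\int_y^1\Big(\frac{1-y^2}{1-\sigma^2}\Big)^{1/2}\Gamma F_{N+1}\,\sigma^{D-1}d\sigma\Big].$$
The substitution $1-\sigma^2=\tau(1-y^2)$ shows that this function is smooth across $y=1$. We have $F_{N+1}=\mathcal O(s^{-k}\mu_N^ay^{-2a-2})$, with support in $y\ge y_N$. This gives $\phi_{N+1}=\mathcal O(s^{-k}\min(1,M))$.

By Lemma 3.2, $\phi=\sum_{j\le N}G\phi_j+\phi_{N+1}$ has the required properties. ∎

### 3.3. Correction of the scales

For $j\le N$ define, using (2.1),
$$\Pi_j(w):=\int_0^{y_j}R(w)\Lambda w\,y^{D-1}dy=\int_0^{y_j}\mathcal Dw\,\Lambda w\,y^{D-1}dy-\mathcal P[w](y_j).\tag{3.4}$$

**Lemma 3.4.** *Let $w$ be admissible and $k\ge\delta$.*

*(a) $\Pi_j(w_0)=\mathcal O(s^{-\delta}I_j)$.*

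*(b) If $\phi=\mathcal O(s^{-k}M)$, then $\Pi_j(w+\phi)-\Pi_j(w)=\mathcal O(s^{-k}I_j)$.*

*(c) Let $\phi=-\sum_{i\le N}\xi_i(s)G\Lambda W_i$ with $\xi_i=\mathcal O(s^{-k})$, and put $\xi_{N+1}=0$. Then*
$$\Pi_j(w+\phi)-\Pi_j(w)=\|\Lambda W\|_{L^2}^2\,\mu_j^2\Big[\xi_j'+\frac{\gamma_j}s\big((a-2)\xi_j-a\xi_{j+1}\big)\Big]+\mathcal O(s^{-k-\delta}I_j).$$

*Proof.* We have $s^{-1}\int_0^{y_j}M^2y^{D-1}dy\lesssim\mu_j^2/s\simeq I_j$ and $y_j^{2a}M(y_j)^2\simeq I_j$. With (3.4), this gives (b).

We now find the leading part of (3.4). Unless $i=n=j$,
$$\int_0^{y_j}W_iW_n\,y^{D-1}dy\lesssim s^{-\delta}\mu_j^2.$$
The same bound holds for $\int_{y_j}^\infty W_j^2y^{D-1}dy$. Hence, up to relative errors $\mathcal O(s^{-\delta})$, we may keep only the $j$-th bubble in the integral in (3.4), replace $G$ by $1$ and $\mathcal D$ by $B\partial_s$, and integrate over $(0,\infty)$. Since $\langle Bh,h\rangle=-\|h\|_{L^2}^2$, the result is
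$$\langle B\partial_sW_j,\Lambda W_j\rangle=\|\Lambda W\|^2_{L^2}\mu_j\mu_j'.$$

With the same accuracy, near $y_j$ we may replace $w$ by $c_W\mu_j^ay^{-2a}+\mu_{j+1}^{-a}$, and $\mathcal P$ by $\frac12y^{2a}((\Lambda w)^2-a^2w^2)$. This gives $\mathcal P=-2a^2c_W(\mu_j/\mu_{j+1})^a$. The leading part of $\Pi_j$ is therefore
$$\|\Lambda W\|_{L^2}^2\big(\mu_j\mu_j'+\omega^2(\mu_j/\mu_{j+1})^a\big).\tag{3.5}$$
It vanishes by (3.1), which proves (a).

In (c), the terms of higher order in $\phi$ are $\mathcal O(s^{-2k}I_j)$. The replacements above apply to the terms linear in $\phi$. Since $\mu\partial_\mu W_\mu=-\Lambda W_\mu$, they yield the derivative of (3.5) along $\mu_ie^{\sigma\xi_i}$ at $\sigma=0$. By (3.1), this is the stated expression. ∎

*Proof of Proposition 3.1.* We show by induction on $k\in\{\delta,2\delta,\dots\}$ that there is an admissible $w$ with
$$R(w)=\mathcal O(s^{-k}\widetilde M),\qquad\Pi_j(w)=\mathcal O(s^{-k}I_j)\quad(j\le N).$$
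For $k=\delta$ take $w=w_0$.

For the inductive step, note that any $\phi=\mathcal O(s^{-k}M)$ satisfies
$$R(w+\phi)=R(w)-\mathcal L_w\phi+\mathcal O(s^{-k-\delta}\widetilde M).\tag{3.6}$$
Apply Lemma 3.3 with $F=R(w)$, and add the resulting $\phi$ to $w$. By (3.6) and Lemma 3.4(b), we obtain $w_1$ with $R(w_1)=\mathcal O(s^{-k-\delta}\widetilde M)$ and $\Pi_j(w_1)=\mathcal O(s^{-k}I_j)$.

Next solve, successively for $j=N,\dots,1$,
$$\xi_j'+\frac{\gamma_j}s\big((a-2)\xi_j-a\xi_{j+1}\big)=-\frac{\Pi_j(w_1)}{\|\Lambda W\|_{L^2}^2\mu_j^2}=\mathcal O(s^{-k-1}).$$
We integrate from infinity if $k>(a-2)\gamma_j$, and from a fixed time otherwise. In both cases $\xi_j=\mathcal O(s^{-k})$.

Set $w_2=w_1-\sum\xi_jG\Lambda W_j$. Since $H\Lambda W=0$, Lemma 3.2(a) and (3.6) give $R(w_2)=\mathcal O(s^{-k-\delta}\widetilde M)$. Lemma 3.4(c) gives $\Pi_j(w_2)=\mathcal O(s^{-k-\delta}I_j)$. This closes the induction. The proposition follows because $\widetilde M$ is bounded by a fixed power of $s$. ∎

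## 4. Decomposition of the solution and modulation

Let $A\ge1$ and $K\ge K_0$ be parameters, where $K_0$ is large in terms of $D$ and $N$. Put
$$\varepsilon(s)=s^{-K-1/2},$$
and take $w$ from Proposition 3.1 with $k=2K+1$. Write $R=R(w)$.

In Sections 4 and 5 we work on $s\ge s_0$, with $s_0$ large in terms of $A$ and $K$. The symbol $o(1)$ refers to $s_0\to\infty$ with $A$ and $K$ fixed. **Implicit constants do not depend on $A$ or $K$.** This is possible because $w-w_0$, with any fixed number of derivatives $s\partial_s$ and $y\partial_y$, is $o(1)M$.

### 4.1. The distinguished directions

Let $\chi_j=\chi(2y/y_j)-\chi(y/y_{j-1})$, where the second term is omitted for $j=1$. Define
$$Z_j=\mu_j^{-1}\chi_j\,z\Lambda w,\qquad C_j=\mu_j^{-1}[\mathcal A,\chi_j]\,z\Lambda w,\qquad\mathcal Y_j=\mu_j^{-D/2}\mathcal Y(y/\mu_j)\chi(y).$$
The function $Z_j$ is supported in $\Omega_j$, so different $Z_j$ are orthogonal. It is $O(\mu_j^{-1}W_j)$, and its $L^2$-rescaling converges to $\Lambda W$. The function $C_j$ is $O(\mu_j^{-1}y^{-2}W_j)$, and is supported where $y\simeq y_{j-1}$ or $y\simeq y_j$. By (3.1),
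$$\|Z_j\|_{L^2}\simeq1,\qquad\|yZ_j\|_{L^2}\lesssim\mu_j,\qquad\|yC_j\|_{L^2}\lesssim s^{-1/2},\qquad|(C_j,Z_j)|\lesssim s^{-1}.\tag{4.1}$$
The upper bounds persist after applying $s\partial_s$ or $y\partial_y$ to $Z_j$ and $C_j$. By (2.2) and $\mathcal Aw+w^p=\mathcal Dw-R$,
$$\|\mathcal L_wZ_j-C_j\|_{L^2}\lesssim s^{-1}.\tag{4.2}$$

Let $n_j=(Z_j,Z_j)$ and $\beta_j=-(\partial_sZ_j+BZ_j,Z_j)$. Integration by parts gives $\beta_j=(1+o(1))n_j$. Also $|n_j'|+|\beta_j'|\lesssim s^{-1}$.

Given a solution in the cone, write
$$t^au=w+g,\qquad g=\sum_{j\le N}b_j(s)Z_j+v,\qquad(v,Z_j)=0.$$
Then
$$\mathcal Dg=\mathcal L_wg+\mathcal N-R,\qquad\mathcal N=f(w+g)-f(w)-f'(w)g,\qquad|\mathcal N|\lesssim|g|^p.$$
We track the quantities
$$\zeta_j=(g_s+Bg,Z_j),\qquad\nu_j=\zeta_j+\beta_jb_j,\qquad\alpha_j^\pm=\langle v_s\pm e_0\mu_j^{-1}v,\mathcal Y_j\rangle,\qquad m=m[t^{-a}v].$$
The bootstrap assumptions are
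$$\|v\|\le A\varepsilon,\qquad X:=\varepsilon^{-1}\big(s^{-1/2}\zeta_j,\ \nu_j,\ \alpha_j^+,\ m\big)\in Q:=[-1,1]^{3N+1}.\tag{4.3}$$
The definitions give
$$\nu_j=n_jb_j'+(v_s+Bv,Z_j),\qquad(v_s,Z_j)=-(v,\partial_sZ_j).\tag{4.4}$$

### 4.2. The initial data

At $s=s_0$ we prescribe $b_j$ and $b_j'$, and we take
$$v=0,\qquad v_s=P\Big(d_0+\sum_{j\le N}d_j\mathcal Y_j\Big),\qquad Ph:=h-\sum_jn_j^{-1}(h,Z_j)Z_j.$$
We have $(1,Z_j)=o(1)$ and $(\mathcal Y_i,Z_j)=o(1)$. So the linear map $d\mapsto(m,\alpha^+)$ converges to an invertible diagonal matrix as $s_0\to\infty$.

Together with (4.4), this shows that each $X_0\in Q$ corresponds to exactly one choice of $(b,b',d)$ with $X(s_0)=X_0$. These data are smooth, depend continuously on $X_0$, and satisfy
$$|d|+\|v(s_0)\|\lesssim\varepsilon(s_0),\qquad\alpha_j^-(s_0)=\alpha_j^+(s_0).\tag{4.5}$$
From now on we consider only such data.

### 4.3. Modulation estimates

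**Lemma 4.1.** *Assume (4.3) on $[s_0,s_1]$. Then, on this interval,*
$$|b_j|\lesssim s^{1/2}\varepsilon,\qquad|b_j'|\lesssim\varepsilon,\qquad|b_j''|\lesssim A\varepsilon,\qquad|\alpha_j^-|\le\varepsilon,\qquad\|g\|\lesssim s^{\gamma_1-K},\tag{4.6}$$
$$|\zeta_j'|\le C_*As^{-K-1},\quad\nu_j'=\nu_j+o(\varepsilon),\quad\mu_j(\alpha_j^\pm)'=\pm e_0\alpha_j^\pm+o(\varepsilon),\quad m'=m+o(\varepsilon),\tag{4.7}$$
*where $C_*$ depends only on $D$ and $N$. Moreover,*
$$\mathcal Dv-\mathcal L_wv=F:=\sum_j(b_jC_j-b_j''Z_j)+F_0+\mathcal N-R,\tag{4.8}$$
*where $F_0$ is supported in $y\le y_N$, and*
$$\|F_0\|_{L^2}+\|yF\|_{L^2}+\sup_{y\ge y_N}y^{a+2}|F|\lesssim\varepsilon.\tag{4.9}$$

*Proof.* The bound on $b_j$ follows from $\beta_jb_j=\nu_j-\zeta_j$. By (4.1) and (4.4),
$$n_jb_j'=\nu_j+O(\mu_j\|v\|)=\nu_j+o(\varepsilon).\tag{4.10}$$
This gives the bounds on $b_j'$ and $\|g\|$. Since $|g|^{p-1}\lesssim y^{-2}\|g\|^{p-1}$ and $p>1$, for $K_0$ large we have
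$$\big\|y(|\mathcal N|+|R|)\big\|_{L^2}+\sup_yy^{a+2}(|\mathcal N|+|R|)\le\mu_1s^{-K-2},\qquad\|g\|^{p+1}=o(\varepsilon^2).\tag{4.11}$$

Differentiating $\zeta_j$ gives
$$\zeta_j'=(g,\mathcal L_wZ_j)+(\mathcal N-R,Z_j)+(g_s+Bg,\partial_sZ_j).$$
By (4.1), (4.2) and (4.11), the right side is
$$O\big(s^{-1/2}\|v\|+s^{-1}(|b_j|+|b_j'|)+s^{-K-2}\big).$$
This is the first bound in (4.7). The second follows from $\nu_j'=\zeta_j'+\beta_jb_j'+\beta_j'b_j$ and (4.10).

To bound $b_j''$, move $B$ onto $Z_j$ in (4.4), and use the second identity there. We get $n_jb_j'=\nu_j+\langle v,Z_j^\sharp\rangle$, where $\|Z_j^\sharp\|_{L^2}+\|\partial_sZ_j^\sharp\|_{L^2}\lesssim1$. Differentiation gives $|b_j''|\lesssim A\varepsilon$.

Substituting the decomposition of $g$ into its equation yields (4.8), with $\|F_0\|_{L^2}\lesssim\sum_j(|b_j'|+|b_j|/s)$. Then (4.9) follows from (4.1) and (4.11).

Next pair (4.8) with $\mathcal Y_j$. The terms $Bv_s$ and $\Lambda(\Lambda+1)v$, and those from $s$-derivatives of $\mu_j$ and $\mathcal Y_j$, contribute $O(\|v\|)$. The function $y^2(w^{p-1}-W_j^{p-1})$ is bounded, and it tends to $0$ for fixed $y/\mu_j$. Hence
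$$\langle(\Delta+pw^{p-1})v,\mathcal Y_j\rangle=e_0^2\mu_j^{-2}\langle v,\mathcal Y_j\rangle+o(\|v\|/\mu_j).$$
We also have $\langle F,\mathcal Y_j\rangle=o(\varepsilon/\mu_j)$, because each $C_i$ is supported at scales separated from $\mu_j$. This gives the equation for $\alpha_j^\pm$.

The bound on $\alpha_j^-$ follows from its equation, from (4.5), and from $\mu_j\varepsilon'/\varepsilon=o(1)$.

Finally, the equation for $m$ follows from (2.5), since $\|y(w^{p-1}-\kappa^{p-1})\|_{L^2}=o(1)$ and $\|y^{-1}\|_{L^2(y\le y_N)}=o(1)$. ∎

## 5. Control of the remainder by compactness

**Proposition 5.1.** *There is $A=A(D,N)$, which may be taken as large as we wish, with the following property. For every $K\ge K_0$ and every sufficiently large $s_0$, if (4.3) holds on $[s_0,s_1]$, then $\|v\|\le\frac12A\varepsilon$ on $[s_0,s_1]$.*

The independence of $A$ from $K$ is what will close the estimate for $\zeta_j$.

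*Proof.* Suppose the statement fails along a sequence $A_n\to\infty$. We obtain $K_n$, times $s_{0,n}\le s_n$, and solutions satisfying (4.3) on $[s_{0,n},s_n]$, with
$$\|v_n(s_n)\|>\tfrac12A_n\varepsilon_n,\qquad\varepsilon_n:=s_n^{-K_n-1/2}.$$
We may take $s_{0,n}$ so large that all $o(1)$ terms tend to $0$ as $n\to\infty$, and $\delta_n:=(K_n+1)/s_{0,n}\to0$.

For $1\le t\le T_n:=e^{s_n-s_{0,n}}$ and $r\le Lt$, define
$$h_n(t,r)=(A_n\varepsilon_n)^{-1}t^{-a}v_n(s_n-\log t,\ r/t).$$
Then $h_n(T_n)=0$, and we extend $h_n$ by zero to $t>T_n$. We have
$$\|\boldsymbol h_n(t)\|_{\mathcal E(Lt)}\lesssim t^{\delta_n},\qquad\|\boldsymbol h_n(1)\|_{\mathcal E(L)}\gtrsim1,\qquad\|\partial_th_n(T_n)\|_{L^2}\lesssim T_n^{\delta_n}/A_n.\tag{5.1}$$
For $t<T_n$,
$$(\partial_t^2-\Delta-V_n)h_n=F_n,\qquad V_n=t^{-2}pw_n^{p-1},\qquad|t\partial_tV_n|\lesssim V_n\lesssim r^{-2}.$$
By (4.9),
$$\|rF_n\|_{L^2}+\sup_{r\ge y_Nt}r^{a+2}|F_n|\lesssim t^{\delta_n}/A_n.\tag{5.2}$$
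Below, $\iint$ denotes integration over $\{1\le t\le\min(T_n,L+2),\ r\le Lt\}$ with respect to $r^{D-1}dr\,dt$.

**Step 1** (The scale of the cone). We claim that
$$h_n\to0\quad\text{and}\quad(\partial_t-\partial_r)h_n\to0\quad\text{locally uniformly on }\{t\ge1,\ 0<r\le Lt\}.\tag{5.3}$$

Along a subsequence, $h_n$ converges locally uniformly on this set to some $h$ with bounded $\mathcal E(Lt)$ norm. On $\{r\ge ct\}$ we have $t^2(V_n-V_0)\to0$ uniformly. Moreover, $|V_nh_n|\lesssim r^{-a-2}t^{\delta_n}$, which is integrable near the axis. So $h$ solves $(\partial_t^2-\Delta-V_0)h=0$, including across the axis. By (4.3), $m[h]=0$.

The function $\varphi_n=r^{a+1/2}h_n$ satisfies
$$(\partial_t+\partial_r)(\partial_t-\partial_r)\varphi_n=\Big(V_n-\frac{a^2-1/4}{r^2}\Big)\varphi_n+r^{a+1/2}F_n.$$
Integrate along $\sigma\mapsto(t+\sigma,r+\sigma)$ up to time $T_n$. On this ray, the similarity variable stays between $\min(r/t,1)$ and $L$, and the right side is $O((t+\sigma)^{\delta_n-3/2})$. By the form of the initial data, the boundary term at $T_n$ is $O(1/A_n)$.

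By dominated convergence, $(\partial_t-\partial_r)\varphi_n$ converges locally uniformly, and $h$ satisfies (2.6). Lemma 2.2 gives $h=0$, and (5.3) follows.

**Step 2** (The scales of the bubbles). We claim that
$$\iint V_nh_n^2\to0.\tag{5.4}$$

Let $\lambda_{j,n}(t)=t\mu_j(s_n-\log t)$, and let $\rho$ be large. Outside the region $r\ge t/\rho$ and the annuli $\rho^{-1}\le r/\lambda_{j,n}\le\rho$, we have
$$r^2V_n\lesssim\rho^{-2}.\tag{5.5}$$
The region $r\ge t/\rho$ is covered by (5.3). It remains to treat the annuli, for fixed $\rho$.

Fix $T>0$. Consider any sequence of intervals $[t_n,t_n+T\lambda_n]$ in the range of integration, where $\lambda_n=\lambda_{j,n}(t_n)$. Along a subsequence, the functions $\lambda_n^ah_n(t_n+\lambda_n\tau,\lambda_nr)$ converge in $C([0,T];L^2_{\rm loc})$ to some $\tilde h$, with $\mathcal E$ norm $O(1)$. By (5.2), $\partial_\tau^2\tilde h+H\tilde h=0$.

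The condition $(v_n,Z_j)=0$ and the fact that $rW\in L^2$ give $\langle\tilde h(\tau),\Lambda W\rangle=0$ for all $\tau$. The bounds $|\alpha_j^\pm|\le\varepsilon$ and $A_n\to\infty$ give $\langle\tilde h(\tau),\mathcal Y\rangle=0$ for all $\tau$.

Thus Lemma 2.1 applies. In the limit $n\to\infty$, the time average of $\int V_nh_n^2$ over the annulus, on any such interval, is bounded by a quantity that tends to $0$ as $T\to\infty$. Consecutive intervals of this kind cover the range of integration, up to a piece of length $o(1)$. Letting $n$, then $T$, then $\rho$ tend to infinity proves (5.4).

**Step 3** (No energy remains at the axis). Let $\mathcal Mh=\chi(r/\rho)\big(r\partial_rh+\frac{D-1}2h\big)$, where now $\rho$ is small. The virial identity reads
$$\frac d{dt}\langle\partial_th_n,\mathcal Mh_n\rangle=-\frac12\int\chi(r/\rho)|\nabla_{t,r}h_n|^2r^{D-1}dr+\langle V_nh_n+F_n,\mathcal Mh_n\rangle+O(e_{n,\rho}).$$
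Here $e_{n,\rho}$ is the squared energy norm of $\boldsymbol h_n$ on $\rho\le r\le2\rho$.

The quantity being differentiated is $O(\rho)$. By (5.2), (5.4) and $r^2V_n\lesssim1$, the time integral of the middle term tends to $0$. Given a small $\rho_0$, for each $n$ there is a dyadic $\rho\in[\rho_0,\sqrt{\rho_0}]$ with $\int e_{n,\rho}\,dt\lesssim|\log\rho_0|^{-1}$. Therefore
$$\limsup_n\iint_{r\le\rho_0}|\nabla_{t,r}h_n|^2\lesssim\sqrt{\rho_0}+|\log\rho_0|^{-1}.$$
Combining this with (5.3), we obtain
$$\iint\big((\partial_t-\partial_r)h_n\big)^2\to0.\tag{5.6}$$

**Step 4** (The energy identity). Let $\vartheta=\vartheta(t+r)\ge0$ be smooth, equal to $1$ for $t+r\le L+1$ and to $0$ for $t+r\ge L+2$. Put $e_n=\frac12(|\nabla_{t,r}h_n|^2-V_nh_n^2)$. Then
$$\frac d{dt}\int_0^{Lt}\vartheta e_nr^{D-1}dr=\int_0^{Lt}\Big[\frac{\vartheta'}2\big(((\partial_t-\partial_r)h_n)^2-V_nh_n^2\big)-\frac\vartheta2(\partial_tV_n)h_n^2+\vartheta F_n\partial_th_n\Big]r^{D-1}dr+\mathcal B_n,$$
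where $\mathcal B_n=\vartheta(Le_n+\partial_th_n\partial_rh_n)r^{D-1}\big|_{r=Lt}$. Since $L\ge1$, (5.3) gives $\mathcal B_n\ge-o(1)$. By (5.1), (5.4) and (5.6),
$$\int_0^Le_n(1,r)\,r^{D-1}dr\le o(1)+\Big|\iint\vartheta F_n\partial_th_n\Big|.\tag{5.7}$$

The last term equals $(A_n\varepsilon_n)^{-2}\big|\int\langle\vartheta F,v_s+\Lambda v\rangle ds\big|$. This integral is over an interval of bounded length, on which $\varepsilon\simeq\varepsilon_n$ and $\vartheta$ has bounded derivatives in $(s,y)$. We treat the terms of (4.8) in turn.

- The terms $F_0$ and $R$ contribute $O(A_n\varepsilon_n^2)$.
- For $b_jC_j$, integrate the $v_s$ term by parts in $s$. By (4.1) and (4.6), the contribution is $O(A_n\varepsilon_n^2)$.
- For $b_j''Z_j$, write $\vartheta=z^{-1}\vartheta|_{y=0}+O(y)$ on the support of $Z_j$. By (4.1) and (4.4), $|\langle\vartheta Z_j,v_s+\Lambda v\rangle|\lesssim\mu_j\|v\|$. The contribution is $O(\mu_jA_n^2\varepsilon_n^2)$.
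- For $\mathcal N$, we may replace $v$ by $g$ at a cost $o(\varepsilon_n^2)$, by (4.11). Let $\mathcal G(w,g)=\int_0^g\mathcal N(w,\sigma)d\sigma$ and $Y=\partial_s+y\partial_y$. Then $\mathcal N\,Yg=Y\mathcal G-(\partial_w\mathcal G)Yw$ and $|Yw|\lesssim w$. Considering separately $|g|\le w/2$ and $|g|>w/2$, we find $|\mathcal G|+|w\partial_w\mathcal G|\lesssim|g|^{p+1}$. The contribution is thus $O(\sup\|g\|^{p+1})=o(\varepsilon_n^2)$.

So the right side of (5.7) tends to $0$.

**Step 5** (Coercivity). Along a subsequence, let $h^j$ be the weak limit of $\lambda_{j,n}(1)^ah_n(1,\lambda_{j,n}(1)\,\cdot)$. As in Step 2, it is orthogonal to $\mathcal Y$ and $\Lambda W$. By (5.3), (5.5) and the separation of scales,
$$\langle V_nh_n(1),h_n(1)\rangle\to\sum_j\langle pW^{p-1}h^j,h^j\rangle,\qquad\liminf_n\|\partial_rh_n(1)\|_{L^2}^2\ge\sum_j\|\partial_rh^j\|_{L^2}^2.$$
By (2.3), the left side of (5.7) is at least $\frac c2\|\nabla_{t,r}h_n(1)\|_{L^2}^2-o(1)$. Hence this norm tends to $0$. Hardy's inequality and $h_n(1,L)\to0$ then give $\|\boldsymbol h_n(1)\|_{\mathcal E(L)}\to0$, contradicting (5.1). ∎

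## 6. Conclusion of the proof

### 6.1. The solution in the cone

Fix $A$ as in Proposition 5.1, and larger than twice the constant in (4.5). Then fix
$$K>\max(K_0,\ 2C_*A,\ \gamma_1+a\gamma_N).$$
Finally take $s_0$ large, and set $t_0=e^{-s_0}$.

For $X_0\in Q$, let $s^*(X_0)$ be the supremum of the times up to which the solution exists and satisfies (4.3). Suppose that $s^*<\infty$ for every $X_0$. By (4.6) and Section 2.1, the solution continues past $s^*$. By Proposition 5.1, we must have $X(s^*)\in\partial Q$.

By (4.7), whenever a coordinate of $X$ equals $\pm1$, its square has a positive derivative. For the coordinates $s^K\zeta_j$ this uses $K>C_*A$. It follows that $s^*$ is continuous, and that $s^*=s_0$ on $\partial Q$. Then $X_0\mapsto X(s^*)$ is a retraction of $Q$ onto $\partial Q$, which is impossible.

So for some $X_0$ the solution exists in the whole cone $\{0<t\le t_0,\ r\le Lt\}$, and
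$$\|g(s)\|\lesssim s^{\gamma_1-K}=o(\eta(s)),\qquad\eta(s):=c_W\mu_N(s)^a.\tag{6.1}$$
Since $w$ is admissible, $\|w-\kappa-M\|+\|(\partial_s+\Lambda)M\|_{L^2}\to0$. This proves (1.3).

Admissibility and (6.1) also give
$$(w+g,\ \partial_s(w+g))=(\kappa+\eta\Gamma,\ 0)+o(\eta)\quad\text{in }H^1\times L^2(1\le y\le L).\tag{6.2}$$
The relative error in (6.2) is uniformly small for $s\ge s_0$, and tends to $0$ as $s\to\infty$.

### 6.2. Comparison with a delayed ODE solution

For $r_0\ge3$ and $\theta>0$ put
$$U_\theta(t)=U(t+\theta),\qquad\Phi(\tau,r)=\tau^{-a}\big(\Gamma(r/\tau)+c_\Gamma r_0/\tau\big).$$
The function $\Phi$ solves $(\partial_\tau^2-\Delta-\ell(\ell+1)\tau^{-2})\Phi=0$. By (2.4), $|\Phi|\lesssim\tau^{-a}$ on $|r-r_0|\le\tau\le3/2$, uniformly in $r_0$. Moreover, if $a\kappa\theta=c_\Gamma\eta r_0$, then
$$t^{-a}\big(\kappa+\eta\Gamma(r/t)\big)=U_\theta(t)+\eta\Phi(t+\theta,r)+O(\theta^2)\tag{6.3}$$
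in $C^1$, near $t=1$ and for $|r-r_0|\le3/2$.

**Lemma 6.1.** *There is $c_0=c_0(D)>0$ with the following property. Let $r_0\ge3$ and $0<\theta,\sigma\le c_0$. Let $\eta$ be either $0$ or $a\kappa\theta/(c_\Gamma r_0)$. Suppose that $H^1\times L^2$ data are given at $t=1$ on $|r-r_0|\le3/2$, and that $\varrho=u-U_\theta-\eta\Phi(t+\theta,r)$ satisfies there*
$$\|\varrho\|_{L^\infty}+\|\partial_t\varrho\|_{L^1(dr)}\le\sigma\theta.$$
*Then the solution exists and is continuous on $\mathcal T=\{0\le t\le1,\ |r-r_0|\le t+\theta\}$. On this set $|u/U_\theta-1|\lesssim\sigma+\theta$, with a constant depending only on $D$.*

*Proof.* Let $\tau=t+\theta$, and let $J(\tau)$ be the supremum of $(r/r_0)^{a+1/2}|\varrho|$ on the corresponding section of $\mathcal T$. Assume that $J\le c'\theta\tau^{-\ell}$ down to a given time, with $c'=c'(D)$ small. Then $|u-U_\theta|\le U_\theta/2$ there, and the quadratic part of the nonlinearity is
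$$O(\eta^2\tau^{-a-2}+\tau^{a-2}J^2).$$
D'Alembert's formula for $r^{a+1/2}\varrho$ gives
$$J(\tau)\le C\sigma\theta+\int_\tau^{1+\theta}(\tau'-\tau)\Big[\Big(\frac{\ell(\ell+1)}{\tau'^2}+C+\frac{C\theta}{\tau'^3}\Big)J(\tau')+C\eta^2\tau'^{-a-2}\Big]d\tau'.$$

Thus $J\le\bar J$, where $\bar J$ solves the corresponding equality. Variation of constants with the solutions $\tau^{-\ell}$ and $\tau^{\ell+1}$ gives
$$\tau^\ell\bar J(\tau)\lesssim\sigma\theta+\eta^2+\int_\tau^{1+\theta}(\tau'+\theta\tau'^{-2})\,\tau'^\ell\bar J(\tau')\,d\tau'.$$
Since $\tau\ge\theta$ and $\eta\lesssim\theta$, Gronwall's inequality yields $J\lesssim(\sigma+\theta)\theta\tau^{-\ell}$. For small $c_0$ this improves the assumption. A solution of the one-dimensional integral equation can be continued while it is bounded, so the lemma follows. ∎

### 6.3. End of the proof: the exterior of the cone

**Small radii.** Let $0<r\le(L-2)t_0$ and $t_1=\min(r/3,t_0)$. Rescale so that $t_1$ becomes $1$; then $r$ becomes $r_0\in[3,L-2]$. By (6.2) and (6.3), Lemma 6.1 applies with $\eta=\eta(-\log t_1)$ and $\sigma=o(1)$.

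So the solution extends continuously down to $t=0$ near the radius $r$, and it is $O(t^{-a})$ there. As $r\to0$,
$$u(0,r)=(1+o(1))\,\kappa\Big(\frac{c_\Gamma}{a\kappa}\,\eta(|\log r|)\,r\Big)^{-a}.$$
Since $\gamma_N=1/(a-2)$, this is (1.4).

**Extension of the data.** Rescale so that $t_0=1$. Put $\eta_0=\eta(s_0)$ and $\theta=c_\Gamma\eta_0L/(a\kappa)$. The formulas of Section 4.2 define smooth data on $r\le L+1$. On $[L-4,L+1]$ they differ from $\boldsymbol U_\theta(1)$ by at most $(C+o(1))\eta_0$. By (2.4), $C$ is independent of $L$.

We multiply this difference by a cut-off equal to $1$ for $r\le L$ and to $0$ for $r\ge L+1$, and continue the data by $\boldsymbol U_\theta(1)$. For $r_0\ge L-2$, the hypothesis of Lemma 6.1 then holds with $\eta=0$ and $\sigma\le C'/L+o(1)$, where $C'=C'(D)$. We choose $L\ge10$ so that $C'/L\le c_0/2$. Thus the solution is bounded on $\{0\le t\le1,\ r\ge L-2\}$.

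**Compact support.** Multiply the data by $\chi(r/\rho)$, with $\rho$ large. This affects only the sets $\mathcal T$ with $r_0\ge\rho-2$. On the base of such a set, the new data are within $O(1/\rho)$ of the constant data $\chi(r_0/\rho)\boldsymbol U_\theta(1)$. The ODE solution with these constant data lies between $0$ and $U_\theta$ on $[0,1]$. By d'Alembert's formula and Gronwall's inequality, the solution stays bounded on $\mathcal T$ once $\rho$ is large, uniformly in $r_0$.

*Proof of Theorem 1.* Undo the last rescaling. Let $u$ be the maximal solution with the smooth, compactly supported data just defined. By uniqueness and finite speed of propagation, it agrees with the solution of Section 6.1 in $\{r\le Lt\}$, and with the bounded solutions above outside this cone.

For every $t_1>0$, the first piece has finite $S$ norm on $[t_1,t_0]$. The second piece is bounded and compactly supported on that interval. Hence $u$ exists on $(0,t_0]$, and we have proved (1.3) and (1.4).

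By (1.4), $u(0,\cdot)\notin L^{2D/(D-2)}(\mathbb R^D)$. Fatou's lemma and the Sobolev inequality give $\|\boldsymbol u(t)\|_{\mathcal E}\to\infty$ as $t\to0$. ∎
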